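\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{Lemma}[teo]{Lemma}
\newtheorem{Proposition}[teo]{Proposition}
\newtheorem{Corollary}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[teo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Optimal rate of convergence to half-space solutions]
{On the optimal rate of convergence to half-space solutions of the thin obstacle problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the thin obstacle problem in $\R^n$, $n\geq4$, near a half-space solution $p$ of frequency $7/2$ which is nondegenerate away from the origin. We prove that a solution having $p$ among its blow-ups converges to it at the rate $|\log r|^{-1/2}$. The bound is optimal: for every such $p$ we construct a solution converging exactly at this rate, whose free boundary is a $C^1$ graph which is not $C^{1,\alpha}$ for any $\alpha>0$. Moreover, the only homogeneous solutions close to $p$ are half-space solutions. The same results hold at every frequency $2m-1/2$, $m\geq2$, for generic nondegenerate profiles.
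\end{abstract}

\maketitle

\section{Introduction and main results}
The subject of this paper is the behavior, at free boundary points of half-integer frequency, of solutions to the thin obstacle problem\footnote{Points of $\R^n$ are written $X=(x,y,w)$, with $x,y\in\R$, $w\in\R^k$ and $k=n-2$. We set $z=x+iy=\sigma e^{i\varphi}$ with $|\varphi|\leq\pi$, and powers are taken with the principal branch. The thin space is $\{y=0\}$, and $B_r'=B_r\cap\{y=0\}$. All functions on $\R^n$ are even in $y$, and rotations fix the $y$-axis. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\partial B_1)$.}
\begin{equation}\label{top}
\begin{cases}
\Delta u=0 &\text{in } B_1\setminus\{y=0\},\\
u\geq0,\quad \mu_u\geq0,\quad u\,\mu_u=0 &\text{in } B_1',
\end{cases}
\qquad\text{where } \mu_u:=-2\lim_{y\to0^+}\partial_yu .
\end{equation}
If the origin belongs to the free boundary, that is, to the relative boundary of the contact set $\{u=0\}\cap B_1'$, then the functions $u(r\,\cdot)/\|u(r\,\cdot)\|$ converge along subsequences $r\to0$ to homogeneous solutions. These are the blow-ups of $u$, and their degree is the frequency of the point. The shape of the free boundary depends on whether the blow-up is unique, and on how fast it is approached (see the survey \cite{FR}).

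At frequency $3/2$ the free boundary is smooth \cite{ACS,DS,KPS}, and the rate is a power of $r$. At even frequencies the blow-up is unique \cite{GP}, with a logarithmic estimate \cite{CSV}. At odd frequencies it is unique \cite{FRS}, with a power rate \cite{SY2}. The remaining frequencies of the planar problem are
\[
\lambda=2m-\tfrac12,\qquad m\geq2,
\]
and they are less understood (see the recent account in \cite{FR2}). The expansions of Franceschini and Serra \cite{FS} apply outside a set of dimension $n-3$, and hence do not decide what happens at a given point. The closest result to ours is due to Savin and Yu \cite{SY1}. In $\R^3$ and for $\lambda=7/2$, they proved that the half-space solutions form an isolated family among the $7/2$-homogeneous ones, and they obtained a rate of convergence to them, in general of logarithmic type. To the best of our knowledge, it was not known whether similar statements hold in higher dimensions, nor whether a power rate can really fail at a half-integer frequency. We answer both questions for the following profiles.

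\begin{Definition}
Let $\Sigma:=\{y=0,\ x\leq0\}$ and $l:=\lambda-\frac12$, an odd integer with $l\geq3$. A \emph{half-space solution} is a $\lambda$-homogeneous solution $p$ with contact set $\Sigma$ up to a null set. Near the edge $\{z=0\}$ it has the form
\begin{equation}\label{pexp}
p=a(w)\re z^{3/2}+a_1(w)\re z^{5/2}+O(\sigma^{7/2}),
\end{equation}
where $a$ and $a_1$ are homogeneous polynomials of degrees $l-1$ and $l-2$. We say that $p$ is \emph{nondegenerate} if
\[
p>0 \ \text{ in }\{y=0,\,x>0\},\qquad \mu_p>0\ \text{ in }\{y=0,\,x<0\},\qquad a>0\ \text{ in }\R^k\setminus\{0\},
\]
and that it is \emph{admissible} if in addition $a$ has no repeated factor in $\R[w]$.
\end{Definition}

Let $n\geq4$. When $\lambda=7/2$, the polynomial $a$ is a positive definite quadratic form in at least two variables, so that every nondegenerate half-space solution is admissible. For larger $\lambda$ the admissible solutions form an open dense subset of the nondegenerate ones, and they always exist (see Section \ref{sec:slit}). Our first result is a bound on the rate.

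\begin{teo}\label{teo1}
Let $n\geq4$ and let $p$ be admissible. If a solution $u$ to \eqref{top} has $p/\|p\|$ as one of its blow-ups at the origin, then there exist $\kappa,C>0$ such that
\begin{equation}\label{upper}
\sup_{B_r}|u-\kappa p|\leq C\,r^\lambda|\log r|^{-1/2}\qquad\forall r\in(0,1/2).
\end{equation}
Moreover, every homogeneous solution, of any degree, which is close enough to $p$ in $L^2(\partial B_1)$ is a rotation of a half-space solution.
\end{teo}

Our second result says that \eqref{upper} cannot be improved, whichever the admissible profile.

\begin{teo}\label{teo2}
Let $n\geq4$ and let $p$ be admissible. There exist a solution $u$ to \eqref{top} and $C>0$ such that
\begin{equation}\label{twosided}
C^{-1}r^\lambda|\log r|^{-1/2}\leq\sup_{B_r}|u-p|\leq C\,r^\lambda|\log r|^{-1/2}\qquad\forall r\in(0,1/2).
\end{equation}
\end{teo}

In particular, an epiperimetric inequality of the kind known at frequency $3/2$ cannot hold near $p$, since it would imply a power rate. The slow convergence is visible in the free boundary.

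\begin{Corollary}\label{cor}
In the situation of \eqref{upper}, the free boundary near the origin is a $C^1$ graph $\{x=g(w)\}$, with $|g(w)|\leq C|w|\,|\log|w||^{-1/2}$. For the solution of Theorem \ref{teo2} one also has $\max_{|w|=r}|g|\geq C^{-1}r|\log r|^{-1/2}$ for small $r$, so that $g$ is not $C^{1,\alpha}$ for any $\alpha>0$.
\end{Corollary}

We do not treat degenerate profiles, such as the planar one $\re z^\lambda$. These are included in \cite{SY1} when $n=3$ and $\lambda=7/2$.\medskip

Let us describe the mechanism. The linearized problem at $p$ has $\lambda$-homogeneous solutions which behave like $c(w)\re z^{1/2}$ near the edge, where $c$ is any homogeneous polynomial of degree $l$. They move the free boundary by $-2c/(3a)$. If $a$ divides $c$, as always happens in $\R^3$, this motion is a rotation. Otherwise the free boundary bends. We show that, in the variable $t=-\log r$, the polynomial $c$ follows to leading order the gradient flow of an explicit quartic form $G\geq0$, which vanishes exactly when $a$ divides $c^2$.

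The link between Jacobi fields which are not integrable and logarithmic convergence goes back to Simon \cite{Si} and Adams--Simon \cite{AS}, for smooth variational problems. We follow their general scheme, and we select the slow solution by a topological argument in the style of \cite{MZ}. To find the reduced equation we test $u$ against harmonic functions which are singular on the edge, as one does with the weight functions of crack theory \cite{Bu}.

\section{Bound on the rate of convergence}
In this section we derive the reduced equation and we prove Theorem \ref{teo1}. From now on $n\geq4$, and $p$ belongs to a fixed compact set $\cK$ of admissible solutions. Constants may depend on $n$, $\lambda$ and $\cK$, and $\delta>0$ is small. We write $O(\delta^{s-})$ for a quantity bounded by $C_\varepsilon\delta^{s-\varepsilon}$ for every $\varepsilon>0$. Given a solution $u$, we set
\[
u_t(X):=e^{\lambda t}u(e^{-t}X),\qquad v_t:=u_t-p .
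\]

\subsection{Monotonicity and comparison}
We recall some standard facts (see \cite{FR,PSU}). Solutions enjoy interior $C^{1,1/2}$ estimates on each side of the thin space \cite{AC}. In particular, at distance $d$ from the free boundary a bounded solution satisfies $|u|\leq Cd^{3/2}$ and $|\nabla u|\leq Cd^{1/2}$. By the Almgren monotonicity formula, if the frequency at the origin is $\lambda$, then $t\mapsto\|u_t\|$ is nonincreasing. Finally, $\Delta u$ is the measure with density $-\mu_u$ on the thin space. Hence, for $v=u-p$,
\begin{equation}\label{sub}
|v| \text{ is subharmonic},\qquad \Delta(v^2)\geq2\,(u\mu_p+p\mu_u)\,\mathcal H^{n-1}|_{\{y=0\}} .
\end{equation}

\subsection{Homogeneous harmonic functions in the slit space}\label{sec:slit}
Let $\Pi_d$ be the space of homogeneous polynomials of degree $d$ in $w$. For $j\in\{\frac12,\frac32,\dots\}$ and $f\in\Pi_d$ there is a unique polynomial $F$, with $F(0,w)=f(w)$, such that
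\[
E_j[f]:=\sigma^j\cos(j\varphi)\,F(\sigma^2,w)
\]
is harmonic outside $\Sigma$. This function vanishes on $\Sigma$ and is homogeneous of degree $j+d$. By separation of variables, the spaces $E_j[\Pi_d]$ are mutually orthogonal and span the functions of $L^2(\partial B_1)$ which are even in $y$. Let $L$ be the operator which multiplies the components of degree $\nu$ by $\lambda-\nu$. We split
\[
v_t=v_t^{<}+v_t^0+v_t^{>},\qquad v_t^0=E_{1/2}[c(t)]+P(t),
\]
according to whether $\nu\leq\lambda-1$, $\nu=\lambda$ or $\nu\geq\lambda+1$. Here $c(t)\in\Pi_l$, and $P(t)$ belongs to
\[
\cP:=\bigoplus_{3/2\leq j\leq\lambda}E_j[\Pi_{\lambda-j}] .
\]
For $e\in\cP$ we denote by $a_e\in\Pi_{l-1}$ the coefficient of $\re z^{3/2}$, as in \eqref{pexp}. Parity will be essential: $a$ and $a_e$ are even in $w$, while $a_1$ and $c$ are odd. Green's formula gives the following identity, of the type used in \cite[Appendix B]{FRS}:
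\begin{equation}\label{moment}
\frac{d}{dt}\langle u_t,e\rangle=\int_{B_1'}(e\,\mu_{u_t}-u_t\,\mu_e)\qquad\forall e\in\cP .
\end{equation}

Half-space solutions belong to $\cP$, because they are $C^{1,1/2}$ on each side of the thin space. For $e\in\cP$ we have $e=x^{3/2}Q$ in $\{y=0,\,x>0\}$ and $\mu_e=|x|^{1/2}\widetilde Q$ in $\Sigma$, with $Q,\widetilde Q$ polynomials in $(x,w)$. Thus $e$ is a nondegenerate solution if and only if $Q$ and $\widetilde Q$ are positive on the corresponding closed half-spheres. This is an open condition in $\cP$, satisfied by $\re z^\lambda+\varepsilon E_{3/2}[|w|^{l-1}]$ for small $\varepsilon>0$. Since $k\geq2$, the forms without repeated factors are open and dense in $\Pi_{l-1}$. Hence the admissible solutions form a nonempty open subset of $\cP$.

\subsection{A Dirichlet-to-Neumann operator on the hemisphere}
For any function $K=K(\sigma,w)$ one has
\begin{equation}\label{conj}
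\Delta\big(\sigma^{-1/2}\cos(\varphi/2)\,K\big)=\sigma^{-1/2}\cos(\varphi/2)\,(\partial_\sigma^2+\Delta_w)K .
\end{equation}
We are thus led to harmonic functions in the half-space $\R^{k+1}_+=\{(\sigma,w):\sigma>0\}$. For $f\in\Pi_l$ we have $E_{1/2}[f]=\sigma^{-1/2}\cos(\varphi/2)K_f$, where $K_f$ is the harmonic polynomial, odd in $\sigma$, with $\partial_\sigma K_f(0,w)=f(w)$. We endow $\Pi_l$ with the scalar product
\[
(c,f):=(k+2l+1)\int_{S^k_+}K_cK_f ,
\]
whose norm $|c|$ is a constant multiple of $\|E_{1/2}[c]\|$.

The $(l+1)$-homogeneous harmonic functions vanishing on $\{\sigma=0\}$ are the $K_f$, and they are odd in $w$. Let $\psi(w)$ be even, $(l+1)$-homogeneous and smooth away from the origin. By the Fredholm alternative on $S^k_+$, it has a unique $(l+1)$-homogeneous harmonic extension $K^\psi$ which is even in $w$. We define
\begin{equation}\label{defG}
\cN\psi:=-\partial_\sigma K^\psi|_{\sigma=0},\qquad G(c):=\frac1{72}\int_{S^{k-1}}\frac{c^2}{a}\,\cN\Big(\frac{c^2}{a}\Big),\quad c\in\Pi_l .
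\end{equation}
Let $\cR:=a\,\Pi_1\subset\Pi_l$, and let $c^\perp$ be the projection of $c$ on $\cR^\perp$. Note that $\cR^\perp\neq\{0\}$, since $k\geq2$ and $l\geq3$.

\begin{Lemma}\label{lemG}
There exists $\theta\in(0,1)$ such that $G(c)=G(c^\perp)$ and $\theta|c^\perp|^4\leq8G(c)\leq\theta^{-1}|c^\perp|^4$. Hence, along a solution of $\hat c\,'=-\nabla G(\hat c)$, the component in $\cR$ is constant, and either $\hat c^\perp\equiv0$ or
\begin{equation}\label{flow}
\theta\leq\frac{d}{dt}|\hat c^\perp|^{-2}\leq\theta^{-1}.
\end{equation}
\end{Lemma}
\begin{proof}
The operator $\cN$ commutes with $O(k)$, so it multiplies a spherical harmonic $\psi$ of even degree $i$ by a real number $\cN_i$. If $i\leq l+1$, the $(l+1)$-homogeneous extension of $\psi$ is a polynomial. Then $K^\psi$ is a polynomial, even in $\sigma$, and $\cN_i=0$. If $i>l+1$, the even reflection of $K^\psi$ is orthogonal on $S^k$ to all polynomials of degree at most $l+1$. Therefore
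\[
\cN_i\int_{S^{k-1}}\psi^2=\int_{S^k_+}\Big(|\nabla_{S^k}K^\psi|^2-(l+1)(l+k)(K^\psi)^2\Big)>0 .
\]
So $\cN$ is symmetric and nonnegative, with kernel $\Pi_{l+1}$. Adding an element of $\cR$ to $c$ changes $c^2/a$ by a polynomial, and hence does not change $G$. Moreover $G(c)=0$ if and only if $a$ divides $c^2$. As $a$ has no repeated factor, this means $c\in\cR$. The bounds follow by homogeneity and compactness, and \eqref{flow} follows from $\frac{d}{dt}|\hat c^\perp|^2=-8G(\hat c)$.
\end{proof}

\subsection{Expansion near the free boundary}
We use the regularity theory at points of frequency $3/2$ in the following form. Let $u$ be a solution with $|u-p|\leq\delta$ in $B_8$. As $\delta\to0$, $u$ approaches $p$ in $C^1_{loc}$ on each side of the thin space. By nondegeneracy, the contact set in $B_6$ agrees with $\Sigma$ outside an $o(1)$-neighborhood of the edge. The points of the edge other than the origin have frequency $3/2$ for $p$. Hence, by \cite{ACS} (see also \cite[Chapter 9]{PSU}), for $1/5<|w|<5$ the contact set is a subgraph $\{x\leq g(w)\}$, with a uniform $C^{1,\alpha}$ bound on $g$.

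By the boundary Harnack and Schauder estimates of De Silva and Savin \cite[Theorems 2.3 and 2.4]{DS}, all the derivatives of $g$ are then uniformly bounded. Moreover, for every $N$ and every point $X_0$ of this graph,
\begin{equation}\label{DS}
u=U_0\,\big(\mathcal T(x,w,\varrho)+O(|X-X_0|^N)\big),\qquad U_0:=\sqrt{(d+\varrho)/2}.
\end{equation}
Here $d$ is the signed distance from $(x,w)$ to the graph, $\varrho=\sqrt{d^2+y^2}$, and $\mathcal T$ is a polynomial. Its degree, its coefficients and the remainder are bounded in terms of $N$.

\begin{Lemma}\label{lemexp}
Let $u$ be a solution with $|u-p|\leq\delta$ in $B_8$, and let $1/4<|w|<4$. Then $|g|+|\nabla g|=O(\delta^{1-})$. There is a function $A(w)=a(w)+O(\delta^{1-})$ such that, for $\zeta:=z-g(w)$ and $|\zeta|\leq\delta^{1/4}$,
\begin{equation}\label{exp}
u(z,w)=p(\zeta,w)+(A-a)\re\zeta^{3/2}+\re\zeta^{1/2}\,\big(O(\delta^{2-})|\zeta|+O(\delta^{1-})|\zeta|^2\big).
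\end{equation}
\end{Lemma}
\begin{proof}
Fix $w$ and a large $N$. On the half-line $y=0$, $x\geq g$, formula \eqref{DS} gives $u^2=\mathcal T_1(x)+O((x-g)^N)$. The polynomial $\mathcal T_1$ vanishes to third order at $g$, by optimal regularity. For $x\geq0$ we have $p^2=x^3Q^2$, with $Q(0,w)=a(w)$. Let $\rho:=\max\{|g|,\delta^{1/N}\}$. The polynomial $\mathcal T_1-x^3Q^2$ is $O(\rho^N)$ on $[g_+,g_++\rho]$, so its second derivative at $g$ is $O(\rho^{N-2})$. That derivative equals $-6a^2g+O(g^2)$. Since $g=o(1)$, we conclude that $\rho=\delta^{1/N}$ and $|g|\leq C\delta^{1-2/N}$. Thus $g=O(\delta^{1-})$. This holds on a slightly larger annulus as well, and interpolation with the bounds on higher derivatives gives $\nabla g=O(\delta^{1-})$.

It follows that $d$, $\varrho$ and $U_0$ equal $\re\zeta$, $|\zeta|$ and $\re\zeta^{1/2}$ up to factors $1+O(\delta^{2-})$. (For $d<0$, use $2U_0^2=y^2/(\varrho-d)$.) In \eqref{DS} the constant term of $\mathcal T$ at $X_0$ vanishes. The linear term gives the $3/2$-homogeneous blow-up at $X_0$, so it has the form $A(2d_0-\varrho)$, where $d_0$ is the linear part of $d$. Restricting to the plane where $w$ is fixed, we obtain
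\[
u=\re\zeta^{1/2}\,\big(\mathcal T_2(\re\zeta,|\zeta|)+O(\delta^{2-})|\zeta|+O(|\zeta|^N)\big),
\]
where the polynomial $\mathcal T_2$ has no constant term, and its linear part contributes $A\re\zeta^{3/2}$.

We can also write $p(\zeta,w)=\re\zeta^{1/2}\,\mathcal T_p(\re\zeta,|\zeta|)$ with $\mathcal T_p$ a polynomial. Since $p$ is Lipschitz, $u(z,w)-p(\zeta,w)=O(\delta^{1-})$. Hence $\re\zeta^{1/2}(\mathcal T_2-\mathcal T_p)=O(\delta^{1-})$ for $|\zeta|\leq\rho$. By scaling and equivalence of norms, the coefficients of degree $i$ of $\mathcal T_2-\mathcal T_p$ are $O(\delta^{1-})\rho^{-i-1/2}$. For $i=1$ this bounds $A-a$. For $|\zeta|\leq\rho$, the terms with $i\geq2$ and the remainder $|\zeta|^N$ add up to $O(\delta^{1-})\rho^{-5/2}|\zeta|^2$. Since $N$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Linear approximation}
In this subsection and in the next one, $u$ is a solution in $B_{e^3}$, continuous up to the boundary, such that for some $T\geq0$
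\begin{equation}\label{H}
\|v_t\|\leq\delta\qquad\forall t\in[-3,T].
\end{equation}
By \eqref{sub}, $|v_t|\leq C\delta$ in $B_8$ for $t\in[0,T]$. We set $\gamma:=1/(10\lambda)$ and $\tau:=|\log\delta|$.

\begin{Lemma}\label{lemlin}
Assume \eqref{H}. For $t\in[0,T]$ and $s\in[0,2]$,
\begin{equation}\label{step}
\|v_{t+s}-e^{sL}v_t\|\leq C\delta^{1+\gamma},\qquad \int_{B_1'}(u_t\mu_p+p\mu_{u_t})\leq C\delta^{2+\gamma}.
\end{equation}
For $t\in[2\tau,T-3\tau]$,
\begin{equation}\label{pointwise}
|v_t-v_t^0|\leq O(\delta^{2-})\,\sigma^{-1/2}\qquad\text{in }B_3\setminus B_{1/3}.
\end{equation}
\end{Lemma}
\begin{proof}
We apply Lemma \ref{lemexp} at all scales between $\eta$ and $1$. The contact set of $u_t$ agrees with $\Sigma$ in $(B_2\setminus B_{\eta/2})\cap\{\sigma\geq\sigma_0/2\}$ in each of the following cases:
\begin{itemize}
\item[(a)] $0\leq t\leq T$, $\eta=\delta^\gamma$ and $\sigma_0=\delta^{3/4}$, since at these scales the rescaled distance from $p$ is at most $C\delta\eta^{-\lambda}=C\delta^{9/10}$;
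\item[(b)] $0\leq t\leq T-\tau$, $\eta=\delta$ and $\sigma_0=\delta^{1-\varepsilon}$, since \eqref{H} covers all these scales.
\end{itemize}
In both cases $|u_t|+|p|\leq C\sigma_0^{3/2}$ in $(B_2\setminus B_{\eta/2})\cap\{\sigma\leq4\sigma_0\}$.

Fix a smooth $\beta:\R\to[0,1]$, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$, and let $\tilde v:=\beta(\sigma/\sigma_0)v_t$. Where $\sigma_0\leq\sigma\leq2\sigma_0$, odd reflection across $\Sigma$ and interior estimates give $|v_t|+\sigma_0|\partial_\sigma v_t|\leq C\sigma_0^{3/2}\cos(\varphi/2)$. Thus in $B_1\setminus B_\eta$ the function $\tilde v$ vanishes on $\Sigma$, and outside $\Sigma$ it satisfies
\[
|\Delta\tilde v|\leq C\sigma^{-1/2}\cos(\varphi/2)\,\mathbf 1_{\{\sigma\leq2\sigma_0\}} .
\]
Let $v^\sharp$ be harmonic in $B_1\setminus\Sigma$, zero on $\Sigma$ and equal to $\tilde v$ on $\partial B_1$. Then $|v^\sharp|\leq C\delta$. Let $\Theta\in C^1$ satisfy $\Theta(0)=0$, $\Theta''=-C$ on $(0,2\sigma_0)$ and $\Theta'=0$ afterwards. By \eqref{conj} and the maximum principle in $(B_1\setminus B_\eta)\setminus\Sigma$,
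\[
|\tilde v-v^\sharp|\leq\sigma^{-1/2}\cos(\varphi/2)\Theta(\sigma)+C\delta(\eta/|X|)^{n-2}.
\]
Since $\Theta\leq C\sigma_0^2$ and $|v_t-\tilde v|\leq C\sigma_0^2\sigma^{-1/2}$, we get
\begin{equation}\label{sharp}
|v_t-v^\sharp|\leq C(\sigma_0^2+\delta\eta)\,\sigma^{-1/2}\qquad\text{in }\overline{B_1}\setminus B_{1/100}.
\end{equation}
Now $\sigma^{-1/2}\in L^2(\partial B_1)$, and $e^{\lambda s}v^\sharp(e^{-s}\cdot)=e^{sL}v^\sharp$ on $\partial B_1$. This gives the first estimate in \eqref{step} in case (a), and the same estimate with error $O(\delta^{2-})$ in case (b).

For the second estimate we use (a). By \eqref{sub}, the integral over $B_\eta'$ is at most $C\delta^2\eta^{n-2}$. Outside $B_\eta'$ the integrand is supported in $\{|x|\leq\sigma_0\}$ and bounded by $C\sigma_0^2$, so it contributes $C\delta^{9/4}$.

Finally, let $t\in[2\tau,T-3\tau]$. We iterate the estimate of case (b) over $\lceil\tau\rceil$ unit steps, forwards for $v^>$ and backwards for $v^<$. We obtain $\|v_{t-2}^>\|+\|v_{t-2}^<\|=O(\delta^{2-})$. Hence the function $v^\sharp$ associated with $t-2$ differs from $v^0_{t-2}$, and therefore from $v_t^0$, by $O(\delta^{2-})$ uniformly in $B_{1/2}$. Rescaling \eqref{sharp} gives \eqref{pointwise}.
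\end{proof}

Iterating \eqref{step} we also find, for $0\leq s\leq t\leq T$,
\begin{equation}\label{hyp}
\|v_t^>\|\leq e^{-(t-s)}\|v_s^>\|+C\delta^{1+\gamma},\qquad \|v_s^<\|\leq e^{-(t-s)}\|v_t^<\|+C\delta^{1+\gamma}.
\end{equation}

\subsection{The reduced equation}
We now follow the components of degree $\lambda$ for times of order $\delta^{-2}$.

\begin{Proposition}\label{prop}
Assume \eqref{H} with $T\leq D\delta^{-2}$, and let $\hat c$ solve $\hat c\,'=-\nabla G(\hat c)$ with $\hat c(0)=c(0)$. Then
\[
|c(t)-\hat c(t)|+\|P(t)-P(0)\|\leq C_D\,\delta^{1+\gamma/2}\qquad\forall t\in[0,T].
\]
\end{Proposition}
\begin{proof}
In the first three steps $t\in[2\tau,T-3\tau]$ and $1/2\leq|w|\leq2$, and $g,A$ are the functions given by Lemma \ref{lemexp} for $u_t$.\smallskip

\emph{Step 1: the coefficients at the edge.} Let $\tilde A:=A-\frac52a_1g$. On the circle $\sigma=\delta^{1/3}$, Taylor's formula in \eqref{exp} and the estimate \eqref{pointwise} give respectively
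\begin{align*}
v_t&=-\tfrac32ag\re z^{1/2}+(\tilde A-a)\re z^{3/2}+O(\delta^{11/6-}),\\
v_t&=c\re z^{1/2}+a_P\re z^{3/2}+O(\delta^{11/6-}).
\end{align*}
Comparing the Fourier coefficients in $\varphi$, we get
\begin{equation}\label{gc}
-\tfrac32ag=c+O(\delta^{5/3-}),\qquad \tilde A=a+a_P+O(\delta^{4/3-}).
\end{equation}
Let $\sigma_0=\delta^{1-\varepsilon}$, and define
\[
h_t(\sigma,w):=\frac{\sigma^{1/2}}{\pi}\int_{-\pi}^{\pi}u_t(\sigma e^{i\varphi},w)\cos(\varphi/2)\,d\varphi .
\]
By \eqref{conj}, $h_t$ is harmonic in $(\sigma,w)$ where $\sigma>\sigma_0/2$, because there $u_t$ vanishes on $\Sigma$ and is harmonic elsewhere. For $\sigma\leq2\sigma_0$ we have $|h_t|\leq C\sigma_0^2$. For $\sigma_0\leq\sigma\leq2\sigma_0$, formula \eqref{exp} reads $u_t=A\re\zeta^{3/2}+a_1\re\zeta^{5/2}+O(\sigma_0^{7/2})$. Expanding $\zeta^j=z^j(1-g/z)^j$, we find there
\begin{equation}\label{hqb}
h_t=q\sigma+b+O(\sigma_0^4),\qquad q:=-\tfrac32Ag+\tfrac{15}8a_1g^2,\qquad b:=\tfrac38Ag^2-\tfrac5{16}a_1g^3 .
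\end{equation}
Since $q^2=\frac94A\tilde Ag^2+O(g^4)$, we have
\[
b=\frac{q^2}{6\tilde A}-\frac5{16}a_1g^3+O(\delta^{4-}).
\]
By \eqref{gc}, $q=c+O(\delta^{5/3-})$, and hence $q^2=2cq-c^2+O(\delta^{10/3-})$. The functions $c^2/a$, $c^2a_P/a^2$ and $a_1c^3/a^3$ are even in $w$. Therefore
\begin{equation}\label{b}
b=\frac{c^2}{6a}+O(\delta^{8/3-}),\qquad b=\frac{cq}{3a}+(\text{an even function of }w)+O(\delta^{10/3-}).
\end{equation}

\emph{Step 2: a Green identity.} Let $R=|(\sigma,w)|$, and let $H$ be smooth in $\{\sigma\geq0\}$ and supported in $\{1/2<R<2\}$. We claim that
\begin{equation}\label{green}
\int_{\R^{k+1}_+}h_t\Delta H=\int_{\{\sigma=0\}}(qH-b\,\partial_\sigma H)\,dw+O(\delta^{3-}),
\end{equation}
and that the error is $O(\delta^{4-})$ if $H$ is the restriction of a smooth function which is odd in $\sigma$.

With $\beta_0(\sigma):=\beta(\sigma/\sigma_0)$ we have $\int h_t\Delta(\beta_0H)=0$, that is,
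\[
\int\beta_0h_t\Delta H=-\int h_t\,(\beta_0''H+2\beta_0'\partial_\sigma H).
\]
On the left we replace $\beta_0$ by $1$. On the right we replace $h_t$ by $q\sigma+b$, and $H$ by its Taylor polynomial $H_0+\sigma H_1$ at $\sigma=0$. Each replacement costs $O(\sigma_0^3)$, and $O(\sigma_0^4)$ in the odd case. The claim follows, because
\[
-\int_0^\infty(q\sigma+b)\big(\beta_0(H_0+\sigma H_1)\big)''d\sigma=qH_0-bH_1 .
\]

Fix a smooth $\chi(R)$ increasing from $0$ to $1$, with $\chi'$ supported in $(1/2,2)$. For a function $F(w)$ let $[F]:=\int\chi'(|w|)|w|^{-k-2l}F\,dw$. If $F$ is $(2l+1)$-homogeneous, then $[F]=\int_{S^{k-1}}F$. Let $K$ be one of the functions $K_f$ or $K^\psi$, let $K^*:=R^{-k-2l-1}K$ be its Kelvin transform, and set
\[
Y_K(t):=\int_{\R^{k+1}_+}h_t\,\Delta(\chi K^*).
\]
The integrand is supported in $\{1/2<R<2\}$. Since $h_t=e^{(l+1)t}h_0(e^{-t}\cdot)$, a change of variables gives $Y_K'=\int h_t\Delta(R\chi'K^*)$. Hence, by \eqref{green},
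\begin{equation}\label{Y}
Y_{K_f}'=-[bf]+O(\delta^{4-}),\qquad Y_{K^\psi}'=[q\psi]+[b\,\cN\psi]+O(\delta^{3-}).
\end{equation}

\emph{Step 3: the equation for $c$.} Define $\bar c(t)\in\Pi_l$ by $(\bar c,f)=-Y_{K_f}$ for all $f\in\Pi_l$. By \eqref{pointwise}, $h_t=K_{c(t)}+O(\delta^{2-})$ in $\{1/2<R<2\}$. Green's formula gives $\int K_c\Delta(\chi K_f^*)=-(c,f)$. Thus $\bar c=c+O(\delta^{2-})$, and every $Y_K$ is $O(\delta)$.

Since $f$ is odd, \eqref{b} and \eqref{Y} give $(\bar c\,',f)=\frac13[qcf/a]+O(\delta^{10/3-})$. Only the even part of $q$ contributes to this bracket, and that part is $O(\delta^{5/3-})$. Hence $\bar c\,'=O(\delta^{8/3-})$, and we may replace $c$ by $\bar c$ in the bracket. Write $\bar c=\sum\bar c_if_i$ in a basis of $\Pi_l$. We apply the second formula in \eqref{Y} to the even functions $\psi_i=f_if/a$, and then the first formula in \eqref{b}. We obtain
\[
(\bar c\,',f)=\frac13\sum_i\bar c_i\,Y_{K^{\psi_i}}'-\frac1{18}\int_{S^{k-1}}\frac{c^2}{a}\,\cN\Big(\frac{cf}{a}\Big)+O(\delta^{10/3-}).
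\]
By \eqref{defG} and the symmetry of $\cN$, the second term on the right is $-(\nabla G(c),f)$. Moreover $\bar c_iY_K'=(\bar c_iY_K)'+O(\delta^{11/3-})$, and $\bar c_iY_K=O(\delta^2)$. So, for $s\leq t$ in $[2\tau,T-3\tau]$,
\begin{equation}\label{intc}
c(t)-c(s)=-\int_s^t\nabla G(c)+O(\delta^{2-})+O(\delta^{10/3-})(t-s).
\end{equation}

\emph{Step 4: the equation for $P$.} Let $t\in[2\tau,T-4\tau]$, and let $e\in\cP$ with $\|e\|=1$. For fixed $w$ with $1/2\leq|w|\leq1$, the integrand of \eqref{moment} is supported between $x=0$ and $x=g$. There \eqref{exp} gives
\[
u_t=a\,(x-g)_+^{3/2}+O(\delta^{5/2-}),\qquad \mu_{u_t}=3a\,(g-x)_+^{1/2}+O(\delta^{3/2-}),
\]
where the second formula is obtained by dividing by $y$ and letting $y\to0^+$. The same formulas hold for $e$ and $\mu_e$, with $a_e$ in place of $a$ and $0$ in place of $g$. Since $\int_0^1s^{3/2}(1-s)^{1/2}ds=\pi/16$, for either sign of $g$ we get
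\[
\int(e\mu_{u_t}-u_t\mu_e)\,dx=\frac{3\pi}{16}\,a\,a_e\,g^3+O(\delta^{4-})=-\frac{\pi}{18}\,\frac{a_e\,c^3}{a^2}+O(\delta^{11/3-}).
\]
The leading term is odd in $w$, so it integrates to zero. The values of $w$ for which the segment meets $\partial B_1$ contribute $O(\delta^{5-})$. By scaling, the same computation applies to each dyadic annulus of radius $r\geq\delta$, with a factor $r^{2\lambda+k}$. The remaining ball contributes $O(\delta^{2\lambda+k})$. Therefore $P'=O(\delta^{11/3-})$.\smallskip

\emph{Conclusion.} The complement of $[2\tau,T-4\tau]$ in $[0,T]$ has length at most $6\tau$. On it, $c$ and $P$ vary by at most $C\tau\delta^{1+\gamma}$, by \eqref{step}. Together with \eqref{intc} and Step 4, this gives
\[
\Big|c(t)-c(0)+\int_0^t\nabla G(c)\Big|+\|P(t)-P(0)\|\leq C_D\,\delta^{1+\gamma/2}\qquad\forall t\in[0,T].
\]
Both $c$ and $\hat c$ stay in a ball of radius $C\delta$, where $\nabla G$ has Lipschitz constant $C\delta^2$. Gronwall's inequality concludes the proof.
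\end{proof}

\subsection{Improvement of the approximation}
We can now halve the distance from the half-space solutions in a time of order $\delta^{-2}$.

\begin{Lemma}\label{lemimp}
There exist $M,D,C,\delta_0>0$ with the following property. Let $u$ be a solution in $B_{e^3}$, continuous up to the boundary, which has frequency $\lambda$ at the origin or is homogeneous. If $\|u_{-3}-p\|\leq\delta\leq\delta_0$, then $\|u_t-p\|\leq M\delta$ for $t\in[-3,D\delta^{-2}]$. Moreover, there exist $\tilde P\in\cP$ and a rotation $\mathcal O$ such that
\[
\|u_{D\delta^{-2}}-(p+\tilde P)\circ\mathcal O\|\leq\delta/2,\qquad\|\tilde P\|+|\mathcal O-I|\leq C\delta .
\]
\end{Lemma}
\begin{proof}
By \eqref{sub}, $\|v_t\|\leq C_0\delta$ on $[-3,0]$. Let $M:=3C_0$, and let $T\leq D\delta^{-2}$ be the largest time up to which $\|v_t\|\leq M\delta$.

For $t\geq0$, as long as $\|v_t\|\leq2M\delta$, formulas \eqref{moment} and \eqref{step} give $|\frac{d}{dt}\langle u_t,p\rangle|\leq C\delta^{2+\gamma}$. We also have $\frac{d}{dt}\|u_t\|^2\leq C\delta^{2+\gamma}$. This follows from monotonicity if the frequency is $\lambda$, and from the fact that $\|u_t\|/\langle u_t,p\rangle$ is constant if $u$ is homogeneous. Hence $\frac{d}{dt}\|v_t\|^2\leq C\delta^{2+\gamma}$, and the bound $2M\delta$ persists up to time $T+|\log\delta|$. By \eqref{hyp}, on $[0,T]$ we have
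\[
\|v_t^<\|=o(\delta),\qquad \|v_t^>\|\leq e^{-t}C_0\delta+o(\delta).
\]
By Proposition \ref{prop} and Lemma \ref{lemG}, also $\|v_t^0\|\leq C_0\delta+o(\delta)$. For fixed $D$ and small $\delta$ this gives $\|v_T\|<M\delta$, and so $T=D\delta^{-2}$.

By \eqref{flow}, $|c^\perp(T)|\leq(\theta D)^{-1/2}\delta+o(\delta)$. We choose $D$ large, and then $\delta_0$ small. For some $\ell\in\Pi_1$ of size $O(\delta)$ we obtain
\[
\|u_T-p-P(T)-E_{1/2}[\tfrac32a\ell]\|\leq\delta/4 .
\]
Let $\mathcal O$ be the rotation generated in unit time by the field $\ell\,\partial_x-x\nabla\ell\cdot\nabla_w$. The derivative of $p$ along this field is $\lambda$-homogeneous, vanishes on $\Sigma$ and is harmonic elsewhere. By \eqref{pexp} it equals $E_{1/2}[\frac32a\ell]+P_\ell$, for some $P_\ell\in\cP$. Set $\tilde P:=P(T)-P_\ell$. By $C^{1,1/2}$ regularity,
\[
(p+\tilde P)\circ\mathcal O=p+P(T)+E_{1/2}[\tfrac32a\ell]+O(\delta^{3/2})\quad\text{on }\partial B_1,
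\]
and the lemma follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{teo1}}
Let $\cK$ be a compact neighborhood of $p$ in $\cP$ made of admissible solutions. Let $u$ be as in Lemma \ref{lemimp}, with $\delta$ small. We apply the lemma repeatedly, with $\delta_j=2^{-j}\delta$, rotating the coordinates at each step. The corrections add up to $O(\delta)$, so the profiles remain in $\cK$. The $j$-th step takes time $3+D\delta_j^{-2}$. Hence there is a rotated half-space solution $p_\infty\neq0$ such that
\begin{equation}\label{rate}
\|u_t-p_\infty\|\leq C(\delta^{-2}+t)^{-1/2}\qquad\forall t\geq0 .
\end{equation}
If $u$ is homogeneous, \eqref{rate} forces its degree to be $\lambda$, and $u=p_\infty$. This proves the second assertion.

If $p/\|p\|$ is a blow-up of $u$, then the frequency is $\lambda$, and the smallness assumption holds after a dilation and a multiplication by a positive constant. By \eqref{rate} the only blow-up is $p_\infty/\|p_\infty\|$, so $p_\infty$ is a positive multiple of $p$. Finally, \eqref{sub} turns \eqref{rate} into \eqref{upper}.\qed

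\section{Solutions with logarithmic rate}
In this section we prove Theorem \ref{teo2}. We fix an admissible $p$, a polynomial $c_0\in\cR^\perp$ with $|c_0|=1$, and a large number $t_*$. We set
\[
\delta(t):=(t+t_*)^{-1/2},\qquad\delta_*:=\delta(0),
\]
and the symbol $o(\cdot)$ refers to $t_*\to\infty$. Let $\cZ$ be the finite dimensional space spanned by $\cP$, by $E_{1/2}[\cR]$ and by the functions $E_j[f]$ of degree less than $\lambda$. These are the directions which do not decay by themselves. If $Z(t)$ is the projection of $v_t$ on $\cZ$, then
\[
v_t=Z(t)+E_{1/2}[c^\perp(t)]+v_t^> .
\]
We will choose the boundary datum so that $\|Z(t)\|\leq\delta(t)$ for all $t\geq0$.

\subsection{A family of solutions on a ball}
For $\xi\in\cZ$ with $\|\xi\|\leq3$, let
\[
F_\xi:=E_{1/2}[c_0]+\xi,\qquad \tilde F_\xi:=\beta(\sigma/\delta_*^\gamma)F_\xi .
\]
On the thin space $p\geq C^{-1}x_+^\lambda$, while $\tilde F_\xi$ vanishes for $x\leq\delta_*^\gamma$. Since $\gamma\lambda<1$, the function $p+\delta_*\tilde F_\xi$ is nonnegative on $B'_{e^3}$. Let $u^\xi$ be the solution in $B_{e^3}$ with the same boundary values. By the comparison principle, it depends continuously on $\xi$ in the uniform norm.

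\begin{Lemma}\label{leminit}
As $t_*\to\infty$, we have $(u^\xi-p)/\delta_*\to F_\xi$ in $H^1(B_{e^3})$, uniformly in $\xi$. In particular $\|v_t\|\leq C\delta_*$ on $[-3,0]$, and $\|v_0-\delta_*F_\xi\|=o(\delta_*)$.
\end{Lemma}
\begin{proof}
We may argue along a sequence for which $\xi$ converges. Since $F_\xi=O(\sigma^{1/2})$, we have $\tilde F_\xi\to F_\xi$ in $H^1$. Let $W:=(u^\xi-p)/\delta_*$. We compare the Dirichlet energies of $u^\xi$ and $p+\delta_*\tilde F_\xi$, and integrate by parts. This gives
\[
\int_{B_{e^3}}|\nabla W|^2+\frac2{\delta_*}\int_{B'_{e^3}}W\mu_p\leq\int_{B_{e^3}}|\nabla\tilde F_\xi|^2 .
\]
On $\Sigma$ we have $W\geq0$, and $\mu_p>0$ almost everywhere. Hence every weak limit of $W$ vanishes on $\Sigma$, equals $F_\xi$ on the boundary, and has energy at most that of $F_\xi$. Since $F_\xi$ is the unique minimizer under these constraints, the limit is $F_\xi$ and the convergence is strong.
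\end{proof}

\subsection{Uniform bounds and choice of the parameter}
For the solution $u^\xi$ we define
\[
\omega_\xi(t):=\max_{0\leq s\leq t}\frac{\|Z(s)\|}{\delta(s)},
\]
which is continuous in $(\xi,t)$.

\begin{Lemma}\label{lemtrap}
Let $t_*$ be large, and suppose that $\omega_\xi(T)\leq4$. Then, with $C$ independent of $\xi$ and $T$,
\begin{equation}\label{trap}
C^{-1}\delta(t)\leq|c^\perp(t)|,\qquad\|v_t\|\leq C\delta(t)\qquad\forall t\in[0,T].
\end{equation}
If moreover $Z(T)=0$, then $\omega_\xi(T)<1$.
\end{Lemma}
\begin{proof}
Let $M$ be a large constant, and let $T'\leq T$ be the largest time up to which $\|v_t\|\leq M\delta(t)$. Let $t_j:=(2^j-1)t_*$, so that $t_{j+1}-t_j=\delta(t_j)^{-2}$. After a translation in $t$, we can apply \eqref{hyp} and Proposition \ref{prop} on each interval $I_j:=[t_j,t_{j+1}]\cap[0,T']$, with $2M\delta(t_j)$ in place of $\delta$.

Starting from Lemma \ref{leminit}, the first estimate in \eqref{hyp} gives $\|v_t^>\|=o(\delta(t))$ on $[0,T']$. We claim that, whenever $t_j\leq T'$,
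\[
\tfrac12\theta\,(t_j+t_*)\leq|c^\perp(t_j)|^{-2}\leq2\theta^{-1}(t_j+t_*).
\]
For $j=0$ this follows from Lemma \ref{leminit}. If it holds for $j$, then Proposition \ref{prop} and \eqref{flow} give, for $t\in I_j$,
\[
\theta(t-t_j)-o(t_j+t_*)\leq|c^\perp(t)|^{-2}-|c^\perp(t_j)|^{-2}\leq\theta^{-1}(t-t_j)+o(t_j+t_*).
\]
This proves the claim for $j+1$. It also shows that $|c^\perp(t)|$ is comparable to $\delta(t)$ on $[0,T']$, with constants depending only on $\theta$. Since $\|Z(t)\|\leq4\delta(t)$, we get $\|v_t\|\leq C\delta(t)$ with $C$ independent of $M$, provided $t_*$ is large in terms of $M$. Choosing $M>C$ we obtain $T'=T$, and \eqref{trap} follows.

Now let $Z(T)=0$ and $s\leq T$. The second estimate in \eqref{hyp}, applied on $[s,T]$, gives $\|v_s^<\|\leq C\delta(s)^{1+\gamma}$. The rest of $Z$ consists of $P$ and of the component of $c$ in $\cR$. By Proposition \ref{prop} and Lemma \ref{lemG}, these vary by at most $C\delta(t_j)^{1+\gamma/2}$ on $I_j$. Summing a geometric series, we get $\|Z(s)\|\leq C\delta(s)^{1+\gamma/2}<\delta(s)$.
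\end{proof}

\subsubsection{Proof of Theorem \ref{teo2}}
Fix $t_*$ large and $T>0$, and define
\[
T_\xi:=\int_0^T\big(1-\beta(\omega_\xi(t))\big)\,dt,\qquad\Psi(\xi):=Z(T_\xi)/\delta_*\in\cZ .
\]
The map $\Psi$ is continuous on the ball $\{\|\xi\|\leq3\}$. On the boundary of the ball, Lemma \ref{leminit} gives $\omega_\xi(0)>2$, so that $T_\xi=0$ and $\Psi(\xi)=\xi+o(1)$. By Brouwer's theorem, $\Psi(\xi)=0$ for some $\xi$.

For this $\xi$ we have $\omega_\xi(T_\xi)\leq2$. Indeed, $\omega_\xi$ is nondecreasing and the integrand vanishes once $\omega_\xi\geq2$, while $\omega_\xi(T_\xi)=0$ if $T_\xi=0$. Lemma \ref{lemtrap} then gives $\omega_\xi(T_\xi)<1$. If we had $T_\xi<T$, the integrand would equal $1$ on an interval longer than $T_\xi$, which is impossible. Hence $T_\xi=T$.

We have shown that the nested compact sets $\{\xi:\omega_\xi(T)\leq1\}$ are not empty. Let $\xi$ belong to all of them. Then $u=u^\xi$ satisfies \eqref{trap} for all $t\geq0$, so that $\|u_t-p\|$ is comparable to $(t+t_*)^{-1/2}$. By \eqref{sub}, this gives \eqref{twosided}.\qed

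\section{Consequences for the free boundary}
It remains to prove Corollary \ref{cor}. Let $u$ satisfy \eqref{upper}, where we may assume $\kappa=1$. For large $t$ we apply Lemma \ref{lemexp} to $u_t$, with $\delta=Ct^{-1/2}$. It shows that, in a punctured neighborhood of the origin, the free boundary is a smooth graph $\{x=g(w)\}$, with
\[
\frac{|g(w)|}{|w|}+|\nabla g(w)|\longrightarrow0\qquad\text{as }w\to0 .
\]
Thus $g$ extends to a $C^1$ function, with $g(0)=0$ and $\nabla g(0)=0$.

For this choice of $\delta$, the bound \eqref{H} holds on $[t/2,2t]$, while $\tau=O(\log t)$. Hence \eqref{gc} applies at time $t$. With $r=e^{-t}$, it reads
\[
\frac{g(rw)}{r}=-\frac{2\,c(t)(w)}{3\,a(w)}+o(t^{-1/2})\qquad\text{uniformly for }|w|=1 .
\]
The upper bound on $g$ follows from $|c(t)|\leq Ct^{-1/2}$. For the solution of Theorem \ref{teo2}, \eqref{trap} gives $|c(t)|\geq|c^\perp(t)|\geq C^{-1}t^{-1/2}$ for large $t$, and the lower bound follows. A $C^{1,\alpha}$ function with $g(0)=0$ and $\nabla g(0)=0$ would satisfy $|g(w)|\leq C|w|^{1+\alpha}$, so $g$ is not $C^{1,\alpha}$ for any $\alpha>0$.\qed

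\end{document}
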